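\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Scattering below the ground state]{Scattering below the ground state for the $k$-dispersion generalized Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing $k$-dispersion generalized Benjamin-Ono equation with dispersion $1\le\beta\le2$. For all $k$ above an absolute constant, even or odd, we prove that every energy space solution below the ground state scatters. This threshold is optimal. For every $k\ge5$ we prove scattering below an explicit fraction of it. The generalized Benjamin-Ono and Korteweg-de Vries equations are included.
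\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of real solutions of the initial value problem (IVP) for the focusing $k$-dispersion generalized Benjamin-Ono equation
\begin{equation}\label{eq}
\begin{cases}
\partial_tu-D^\beta\partial_xu+\partial_x(u^{k+1})=0,\qquad x,t\in\R,\\
u(0)=u_0.
\end{cases}
\end{equation}
Here $1\le\beta\le2$, $k>2\beta$ is an integer, and $D^\beta$ has symbol $|\xi|^\beta$. The endpoints $\beta=1$ and $\beta=2$ are the generalized Benjamin-Ono (gBO) and Korteweg-de Vries (gKdV) equations. The critical Sobolev index is $s_k=1/2-\beta/k>0$, and the flow conserves
\[
M(u)=\int u^2\,dx,\qquad E(u)=\frac12\int|D^{\beta/2}u|^2\,dx-\frac1{k+2}\int u^{k+2}\,dx .
\]
We say that $u$ \emph{scatters} as $t\to\pm\infty$ if $e^{-tD^\beta\partial_x}u(t)$ converges in $H^{\beta/2}(\R)$. The solitary wave $Q(x-t)$ does not scatter. Here $Q$ is the ground state of $D^\beta Q+Q=Q^{k+1}$; see \cite{We} for its existence and \cite{AT,FL} for its uniqueness.

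Farah, Linares and Pastor \cite{FLP} considered data satisfying
\begin{align}
\|D^{\beta/2}u_0\|_{2}^{s_k}\|u_0\|_{2}^{\beta/2-s_k}&<\|D^{\beta/2}Q\|_{2}^{s_k}\|Q\|_{2}^{\beta/2-s_k},\label{H1}\\
E(u_0)^{s_k}M(u_0)^{\beta/2-s_k}&<E(Q)^{s_k}M(Q)^{\beta/2-s_k}.\label{H2}
\end{align}
(The first condition implies $E(u_0)\ge0$.) They proved that \eqref{H1} persists in time, and deduced global existence for $1<\beta<2$ and for $\beta=1$, $k\ge5$. The case $\beta=2$ is in \cite{FLP0}. For the Schr\"odinger equation, the analogous conditions are known to give scattering as well \cite{KM,HR,DHR}. The proofs rely on a virial identity that has no direct counterpart for \eqref{eq}.

Scattering for \eqref{eq} is known for small data \cite{KPV2,MR2,CLS1}. The large data results concern the \emph{defocusing} equation with $k$ even. They rest on Tao's observation \cite{Ta} that the centers of mass and of energy separate. See Dodson \cite{Do} and Farah, Linares, Pastor and Visciglia \cite{FLPV} for gKdV, Kim and Kwon \cite{KK} for gBO, and Campos, Linares and Santos \cite{CLS2} for $1<\beta\le2$. For the focusing mass-critical gKdV equation, \cite{KKSV} gives a conditional reduction to almost periodic solutions. To our knowledge, scattering up to the ground state has not been proved for any pair $(\beta,k)$.

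Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $k_0$ with the following property. Let $\beta\in[1,2]$ and $k\ge k_0$. If $u_0\in H^{\beta/2}(\R)$ satisfies \eqref{H1} and \eqref{H2}, then the solution of \eqref{eq} is global and scatters as $t\to+\infty$ and as $t\to-\infty$.
\end{theorem}

No symmetry, sign or decay of the data is assumed. The threshold is optimal: $\lambda Q$ satisfies the hypotheses for all $0<\lambda<1$, while $Q$ does not scatter. For smaller powers we lose an explicit factor.

\begin{theorem}\label{second}
Let $\beta\in[1,2]$ and $k\ge5$. The same conclusion holds if $u_0\in H^{\beta/2}(\R)$ satisfies \eqref{H1} and
\begin{equation}\label{H3}
E(u_0)^{s_k}M(u_0)^{\beta/2-s_k}<50^{-\beta/k}\,E(Q)^{s_k}M(Q)^{\beta/2-s_k}.
\end{equation}
\end{theorem}

\begin{remark}
Large data scattering for odd $k$ is listed as open in \cite{CLS2}. For such $k$ the map $u\mapsto-u$ reverses the sign of the nonlinearity, so both theorems cover either sign.
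\end{remark}

\begin{remark}
The natural goal is Theorem \ref{main} for all $k\ge5$, and we do not reach it. The constant $k_0$ is effective, but we have not computed it. For $5\le k<k_0$ the region between \eqref{H3} and \eqref{H2} remains open, and we do not treat $k\le4$.
\end{remark}

The main new point is that Tao's functional, which vanishes at $Q$, is positive in the whole region \eqref{H1}--\eqref{H2} when $k\geq k_0$. That region is defined at the level of $H^{\beta/2}$, while the functional involves $H^\beta$. We connect the two by applying the sharp Gagliardo-Nirenberg inequality to a suitable nonlinear function $g(u)$, and then using the Stroock-Varopoulos inequality \cite{Va}. No formula for $Q$ and no spectral information is needed. The rest of the proof follows the compactness and rigidity scheme of Kenig and Merle \cite{KM}. In place of a perturbation theory, we count the time intervals on which a solution concentrates, in the spirit of Bourgain \cite{Bo} and Nakanishi \cite{Na}.

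Section 2 contains the local theory and a scattering criterion. The positivity of Tao's functional is proved in Section 3, and the two theorems in Section 4.

Throughout, $1\le\beta\le2$ and $k\ge5$. We write $H=H^{\beta/2}(\R)$, $A=D^\beta$, $U(t)=e^{tA\partial_x}$, $K(u)=\|D^{\beta/2}u\|_2^2$, $f(u)=u^{k+1}$, and
\[
p=k+1,\qquad q=k+2,\qquad \sigma=\frac k{2\beta},\qquad\theta=\frac kq,\qquad\gamma=\frac\theta\beta=\frac{2\sigma}q .
\]

\section{Local theory in the energy space}

We use the following known result. For $\beta>1$ see \cite{KPV2,FLP,CLS1}. For $\beta=1$ see \cite{MR1,Ve} and \cite[Theorems 1.1 and 1.2]{KK}. The sign of the nonlinearity and the parity of $k$ play no role in it.

\begin{theorem}\label{lwp}
For each $\rho>0$ there is $T>0$ such that \eqref{eq} has a solution $u\in C([-T,T];H)$ whenever $\|u_0\|_H\le\rho$. It conserves $M$ and $E$, depends continuously on $u_0$, and retains any higher Sobolev regularity of $u_0$. It is bounded by $C(\rho)$ in an auxiliary space $X_T$, defined by mixed Lebesgue norms of $u$, of its derivatives or of its dyadic pieces. It is the only solution in $C([-T,T];\dot H^{s_k})\cap X_T$.
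\end{theorem}

\begin{corollary}\label{weak}
Let $u_n$ be global solutions, bounded in $L^\infty(\R;H)$, with $u_n(0)\rightharpoonup v(0)$ in $H$. Then the solution $v$ is global, and $u_n(t_n)\rightharpoonup v(t)$ whenever $t_n\to t$.
\end{corollary}

\begin{proof}
The derivatives $\partial_tu_n$ are bounded in $H^{-3}$. By the Arzel\`a-Ascoli and Rellich theorems, a subsequence converges weakly in $H$, locally uniformly in time, to a solution of the equation. The limit is bounded in $H$ and Lipschitz in $H^{-3}$, hence continuous in $H^{s_k}$. It lies in $X_T$ by lower semicontinuity of the norms. By uniqueness it equals $v$.
\end{proof}

Let $P_N$, $N\in2^\Z$, be the Littlewood-Paley projections. Recall the smoothing and maximal estimates of \cite{KPV1}:
\begin{equation}\label{kpv}
\|D^{\beta/2}U(t)\phi\|_{L^\infty_xL^2_t}+\|D^{-1/4}U(t)\phi\|_{L^4_xL^\infty_t}\le C\|\phi\|_2 .
\end{equation}

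\begin{lemma}\label{lin}
Let $u_t-Au_x=F_x$ on $I=[t_0,t_1]$. If $4/r+2/s\le1$, then
\[
\|P_Nu\|_{L^r_xL^s_I}\le CN^{\kappa(r,s)}\big(\|P_Nu(t_0)\|_2+N^{1-\beta/2}\|P_NF\|_{L^1_xL^2_I}\big),
\]
where $\kappa(r,s)=\frac12-\frac1r-\frac{\beta+1}s$.
\end{lemma}

\begin{proof}
By scaling and H\"older's inequality, it suffices to take $N=1$ and $(r,s)=(\infty,\infty)$, $(4,\infty)$ or $(\infty,2)$. The free term is handled by \eqref{kpv} and Bernstein's inequality. For the Duhamel term, the first pair follows from the dual smoothing estimate. The second follows from \eqref{kpv} and the Christ-Kiselev lemma for reversed norms \cite{MR2}. The third follows, as in \cite{KPV2}, from Plancherel's theorem in $t$, since
\[
\sup_{x,\tau}\Big|\int\frac{e^{ix\xi}\psi(\xi)}{\xi|\xi|^\beta-\tau\pm i0}\,d\xi\Big|<\infty\qquad\text{for }\psi\in C_c^\infty(\R\setminus\{0\}).\qedhere
\]
\end{proof}

We measure concentration by $d(u)=\sup_y\|u\|_{L^2(y,y+1)}$.

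\begin{proposition}\label{small}
For each $\rho>0$ there are $\varepsilon,C>0$ with the following property. If a solution satisfies $\|u(t)\|_H\le\rho$ and $d(u(t))\le\varepsilon$ on an interval $I$, then
\[
\|f(u)\|_{L^{5/3}(I;L^1)}\le C .
\]
If $I$ is a half-line, then $u$ scatters at its infinite end.
\end{proposition}

\begin{proof}
Write $f=f(u)$ and put
\[
W(I)=\|f\|_{L^1_xL^2_I}+\Big(\sum_{N>1}N^2\|P_Nf\|^2_{L^1_xL^2_I}\Big)^{1/2},\qquad Y=\rho+W(I).
\]
We first show that $W(I)\le C$. By Theorem \ref{lwp} and Fatou's lemma, we may assume that $I=[t_0,t_1]$ and that $u$ is smooth. Then all derivatives of $u$ lie in $L^2_xL^\infty_I\cap L^\infty$. So $W$ is finite, continuous in $t_1$, and tends to $0$ as $t_1\to t_0$.

Let $c_N$ be the expression in parentheses in Lemma \ref{lin}, with $F=-f$. Then
\[
\sup_{N\le1}c_N+\Big(\sum_{N>1}N^\beta c_N^2\Big)^{1/2}\le CY .
\]
The pairs $(k,\infty)$, $(p,2p)$ and $(p,5p/3)$ are admissible and have $0<\kappa<1/2$. So the corresponding norms of $u$ are at most $CY$, and the very low and very high frequencies contribute an arbitrarily small multiple of $Y$.

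For fixed $N$ we have $\|P_Nu\|_{L^\infty}\le C_N\varepsilon$. Interpolating this with the pairs $(4,\infty)$ and $(5,10)$, we get for each $\delta>0$
\[
Z:=\|u\|_{L^k_xL^\infty_I}+\|u\|_{L^p_xL^{2p}_I}\le\delta Y+C_\delta\varepsilon .
\]
Now use Meyer's telescoping sum $f=\sum_N\big(f(P_{\le N}u)-f(P_{\le N/2}u)\big)$. Its $N$-th term has frequencies $O(N)$, and is the product of $P_Nu$ with a function of norm $O(Z^k)$ in $L^1_xL^\infty_I$. Therefore
\[
\|P_Nf\|_{L^1_xL^2_I}\le CZ^k\sum_{N'\ge cN}(N')^{-\beta/2}c_{N'} .
\]
Since $\beta\ge1$, Schur's test gives
\[
W\le Z^p+CZ^kY\le C(\delta Y+C_\delta\varepsilon)^kY.
\]
Choose $\delta$ and then $\varepsilon$ small. A continuity argument gives $W\le\rho$. By Minkowski's inequality,
\[
\|f\|_{L^{5/3}_IL^1_x}\le\|u\|^p_{L^p_xL^{5p/3}_I}\le C.
\]

Finally, the dual smoothing estimate gives
\[
\|U(-t')u(t')-U(-t)u(t)\|_H\le CW([t,t']).
\]
By dominated convergence, the right side tends to zero at the infinite end of a half-line.
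\end{proof}

Conversely, if $u$ scatters, then $d(u(t))\to0$ by the decay of linear waves.

\section{Monotonicity below the ground state}

The sharp Gagliardo-Nirenberg inequality \cite{We,ABLS,FL} reads
\begin{equation}\label{GN}
\|u\|_q^q\le C_*K(u)^\sigma M(u)^{q/2-\sigma},
\end{equation}
with equality at $Q$. The Pohozaev identities give $K(Q)=\gamma\|Q\|_q^q$. Set
\[
\X(u)=\gamma C_*K^{\sigma-1}M^{q/2-\sigma},\qquad
\Y(u)=\gamma C_*\Big(\frac{2\sigma E}{\sigma-1}\Big)^{\sigma-1}M^{q/2-\sigma},
\]
the latter when $E\geq0$. Then $\X(Q)=\Y(Q)=1$. Conditions \eqref{H1}, \eqref{H2} and \eqref{H3} say, respectively, that $\X(u_0)<1$, $\Y(u_0)<1$ and $\Y(u_0)<1/50$.

For $u\in H^\beta$ let
\begin{align*}
J_M(u)&=(\beta+1)K(u)-\frac{2p}q\int u^q,\\
J_E(u)&=\frac{\beta+1}2\|Au\|_2^2-\frac{\beta+2}2\ip{Au}{f(u)}+\frac12\|f(u)\|_2^2 .
\end{align*}
Formally, $-J_M$ and $-J_E$ are the time derivatives of the first moments of mass and of energy. Tao's functional is
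\[
G(u)=M(u)J_E(u)-E(u)J_M(u).
\]
For $u\ne0$ define $\alpha>0$ by $M\|Au\|_2^2=(1+\alpha^2)K^2$. The goal of this section is the following estimate.

\begin{proposition}\label{coer}
There is an absolute constant $k_0$ such that the following holds for $u\in H^\beta\setminus\{0\}$ with $\X(u)\le1$.
\begin{itemize}
\item[(i)] If $k\ge k_0$ and $\Y(u)\le1$, then $G(u)\ge\frac14\big(1-\Y(u)^{1/4}\big)\alpha^2K^2$.
\item[(ii)] If $k\ge5$ and $\Y(u)\le1/50$, then $G(u)\ge\frac17\alpha^2K^2$.
\end{itemize}
\end{proposition}

We first isolate the focusing part of the nonlinearity. Let $\omega=u^k$ if $k$ is even, and $\omega=\max(u,0)^k$ if $k$ is odd. Put
\[
f_1=\omega u,\qquad f_2=f(u)-f_1,\qquad P_1=\int uf_1,\qquad P_2=-\int uf_2 .
\]
Thus $P_1,P_2\ge0$, $\int u^q=P_1-P_2$ and $\|u\|_q^q=P_1+P_2$. For even $k$ we have $f_2=0$. Define
\[
\eta_i=\frac{P_i}{C_*K^\sigma M^{q/2-\sigma}},\qquad\eta=\eta_1+\eta_2\le1,\qquad m_i=\frac{\gamma P_i}K=\eta_i\X,\qquad m=m_1 .
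\]
We have $E\ge\frac K2(1-m/\sigma)$. Hence, for $u\in H$ with $\X(u)\le1$,
\begin{equation}\label{trap}
E\ge\frac{\sigma-1}{2\sigma}K,\qquad m\le\X\le\Y,\qquad
\eta_1\Y\ge m\Big(\frac{\sigma-m}{\sigma-1}\Big)^{\sigma-1}.
\end{equation}

The next lemma is the key step. It gives a lower bound for $\ip{Au}{f_1}$ that is an equality at $Q$, where $\tau=\eta_1=1$.

\begin{lemma}\label{key}
Let $u\in H^\beta$ with $P_1>0$, and set
\[
\tau=\frac{P_1}{\|f_1\|_2^2}\Big(\gamma\frac{\ip{Au}{f_1}}K+(1-\gamma)\frac{P_1}M\Big),\qquad j=\frac{2(k+2)}{k+4}.
\]
Then $\tau>0$. If $\tau\le1$, then $\eta_1\le(\tau e^{1-\tau})^j$.
\end{lemma}

\begin{proof}
For $\beta<2$, $K(v)$ is a constant multiple of
\[
\iint\frac{|v(x)-v(y)|^2}{|x-y|^{1+\beta}}\,dx\,dy,
\]
and for $\beta=2$ it equals $\int v_x^2$. Thus $\ip{Au}{\Gamma(u)}\ge0$ for nondecreasing $\Gamma\in C^1$ with $\Gamma(0)=0$. In particular $\tau>0$.

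Suppose in addition that $g(0)=0$ and $(g')^2\le\Gamma'$. By the Cauchy-Schwarz inequality, $(g(a)-g(b))^2\le(a-b)(\Gamma(a)-\Gamma(b))$. This gives the Stroock-Varopoulos inequalities
\begin{equation}\label{SV}
K(g(u))\le\ip{Au}{\Gamma(u)},\qquad M(g(u))\le\ip u{\Gamma(u)} .
\end{equation}

Let $\nu=4/(k+4)$ and $s\ge0$. Regarding $\omega$ as a function of $u$, we choose
\[
\Gamma(u)=u(1+s\omega),\qquad g(u)=u\,(1+s\omega/\nu)^{\nu/2}.
\]
Write $y=s\omega/\nu$ and $w=(1-\nu)y/(1+y)$. Using $u\omega'=k\omega$ and $k\nu=4(1-\nu)$, we find
\[
(g')^2=(1+y)^\nu(1+2w)^2,\qquad\Gamma'=(1+y)(1+3w).
\]
Bernoulli's inequality gives $(1+y)^{\nu-1}\le1-w$. Moreover $(1-w)(1+2w)^2=1+3w-4w^3$. Hence $(g')^2\le\Gamma'$.

Since $j=\nu q/2\ge1$, Jensen's inequality for the measure $u^2\omega\,dx/P_1$ yields
\[
\|g(u)\|_q^q\ge\int u^2\omega\,(1+s\omega/\nu)^j\ge P_1(1+z)^j,\qquad z=\frac{s\|f_1\|_2^2}{\nu P_1}.
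\]
On the other hand, \eqref{GN}, \eqref{SV} and the arithmetic-geometric mean inequality give
\begin{align*}
\|g(u)\|_q^q&\le C_*\big(K+s\ip{Au}{f_1}\big)^\sigma(M+sP_1)^{q/2-\sigma}\\
&\le C_*K^\sigma M^{q/2-\sigma}(1+\nu\tau z)^{q/2}.
\end{align*}
Thus $\eta_1^{2/q}\le(1+\nu\tau z)(1+z)^{-\nu}$ for all $z\ge0$. When $\tau\le1$ we may take $1+z=\frac{1-\nu\tau}{\tau(1-\nu)}$, which gives
\[
\eta_1^{2/q}\le\tau^\nu\Big(1+\frac{\nu(1-\tau)}{1-\nu}\Big)^{1-\nu}\le(\tau e^{1-\tau})^\nu .\qedhere
\]
\end{proof}

\begin{lemma}\label{alg}
Suppose that $0<m\le\tau_0\le\min(\tau,1)$, and let $\lambda=m/\tau_0$. Then
\[
\frac{2G}{K^2}\ge(1-\lambda)(\beta+1-\lambda)\alpha^2
-\frac m{\gamma^2}\big[(\beta+2-2\lambda)(1-\tau_0)+\theta^2(1-m)\big]-\frac{3m_2}\gamma .
\]
If $m=0$, this holds for every $\lambda\in[0,1]$.
\end{lemma}

\begin{proof}
With $f=f(u)$ and $P=\int u^q$, expanding the definition of $G$ gives
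\[
2G=(\beta+1)\alpha^2K^2-(\beta+2)M\ip{Au}f+M\|f\|_2^2+\Big(2+\frac{2\beta}q\Big)KP-\frac{4p}{q^2}P^2 .
\]
Let $G_1$ be the same expression with $f_1,P_1$ in place of $f,P$. As $f_2$ is a nonincreasing function of $u$, we have $\ip{Au}{f_2}\le0$. Also $f_1f_2=0$, $M\|f_2\|_2^2\ge P_2^2$ and $4p\le q^2$. Therefore
\[
2G\ge2G_1-3KP_2=2G_1-3m_2K^2/\gamma .
\]
If $m=0$, then $2G_1=(\beta+1)\alpha^2K^2$ and we are done.

Otherwise we project orthogonally to $u$, setting $a=Au-\frac KMu$ and $b=f_1-\frac{P_1}Mu$. Then $M\|a\|_2^2=\alpha^2K^2$. Since $\beta K=\theta P_1/m$,
\[
2G_1=M\big[(\beta+1)\|a\|_2^2-(\beta+2)\ip ab+\|b\|_2^2\big]-\theta^2(1-m)\frac{P_1^2}m .
\]
The bracket equals
\[
(1-\lambda)(\beta+1-\lambda)\|a\|_2^2+(\beta+2-2\lambda)\Big(\ip ab-\frac{\|b\|_2^2}\lambda\Big)
+\lambda(\beta+2-\lambda)\Big\|a-\frac b\lambda\Big\|_2^2 .
\]
The definition of $\tau$ can be written as
\[
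m\ip ab+\frac{P_1^2}M=\tau\Big(\|b\|_2^2+\frac{P_1^2}M\Big).
\]
Since $\tau\ge\tau_0$, it follows that
\[
\ip ab-\frac{\|b\|_2^2}\lambda\ge-(1-\tau_0)\frac{P_1^2}{mM}.
\]
It remains to note that $P_1^2/m=mK^2/\gamma^2$.
\end{proof}

The negative terms in Lemma \ref{alg} will be absorbed by the following uncertainty principle. It says that near optimizers of \eqref{GN} are spread out in frequency.

\begin{lemma}\label{unc}
Let $u\in H^\beta\setminus\{0\}$.
\begin{itemize}
\item[(i)] For every $k\ge5$ we have $\eta\le\dfrac{100}{9\beta^2}\alpha^2$.
\item[(ii)] There is an absolute constant $k_0\ge60$ such that $\eta\le\alpha^2/250$ for $k\ge k_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Both $\eta$ and $\alpha$ are invariant under $u\mapsto\mu u(\lambda\,\cdot)$, so we may assume $M=K=1$. With $h=\|u\|_\infty$ we then have $\eta\le h^k/C_*$.

Apply the Cauchy-Schwarz inequality to $\int|\widehat u|$ with the weight $(|\xi|^\beta-1)^2+\alpha^2$. With $\mu=1-1/\beta\in[0,1/2]$, this gives
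\begin{equation}\label{sup}
h^2\le\frac{2\alpha}\beta\cdot\frac\alpha\pi\int_0^\infty\frac{r^{-\mu}\,dr}{(r-1)^2+\alpha^2}\le\frac{2\alpha}\beta .
\end{equation}
The last step is clear if $\mu=0$. If $\mu>0$, the second factor is a Poisson integral, and its value is
\[
|\zeta|^{-\mu}\,\frac{\sin(\mu(\pi-\arg\zeta))}{\sin\mu\pi}\le1,\qquad\zeta=1+i\alpha .
\]

(i) We may assume $\alpha\le0.3\beta$, since $\eta\le1$. The Gaussian $(2/\pi)^{1/4}e^{-x^2}$ has $M=1$ and $K\le1$. Hence $C_*\ge(2/q)^{1/2}(2/\pi)^{k/4}$, and
\[
\eta\le(q/2)^{1/2}\big(0.3\sqrt{2\pi}\,\big)^{k/2}\Big(\frac\alpha{0.3\beta}\Big)^{k/2}.
\]
The product of the first two factors decreases with $k$ and is less than $0.92$ at $k=5$. This proves (i).

(ii) We may assume $\alpha^2\le250$. Then $h\le6$ and $\|u\|_{H^1}+\|Au\|_2\le C$. All constants in this paragraph are absolute. After a translation and a change of sign, $u(0)=h$, so $u(x)\ge h-C|x|^{1/2}$. Fix $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. For $0<\ell<1$ let
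\[
v=u+\ell^{3/2}\zeta(\cdot/\ell).
\]
Then $M(v)\le1+C\ell^2$, and
\[
K(v)\le1+2\ell^2\|Au\|_2\|\zeta\|_2+C\ell^{4-\beta}\le1+C\ell^2 .
\]
Also $v\ge h+\ell^{3/2}-C\ell^2$ on $|x|\le\ell^4$. Apply \eqref{GN} to $v$ and fix $\ell$ small. We obtain an absolute $\delta>0$ such that $C_*\ge2\ell^4(h+\delta)^q$. Since $h^4\le4\alpha^2$ by \eqref{sup},
\[
\eta\le\frac{2\alpha^2}{\ell^4\delta^6}\Big(\frac6{6+\delta}\Big)^{k-4}.
\]
This is at most $\alpha^2/250$ for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coer}]
(i) Suppose first that $m>0$. We claim that $\tau\ge m^{3/4}$, and we may assume $\tau<1$. Let
\[
I(x)=\int_0^x(1-e^{-y})\,dy,\qquad x_0=\log(1/m).
\]
Lemma \ref{key} says that $jI(\log(1/\tau))\le\log(1/\eta_1)$. By \eqref{trap}, $\Y\le1$ and $\sigma\ge k/4$,
\[
\log\frac1{\eta_1}\le\int_0^{x_0}\frac{1-e^{-y}}{1-e^{-y}/\sigma}\,dy\le\frac k{k-4}I(x_0).
\]
For $k\ge60$ we have $\frac k{j(k-4)}\le\frac9{16}$. The concavity of $1-e^{-y}$ gives $\frac9{16}I(x_0)\le I(\frac34x_0)$. As $I$ is increasing, the claim follows.

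Apply Lemma \ref{alg} with $\tau_0=m^{3/4}$ and $\lambda=m^{1/4}$; this is also allowed when $m=0$. The bracket in that lemma is at most $16(1-\lambda)$. Moreover $m\le\eta$, and
\[
m_2\le\eta-\eta_1\le\eta(1-\eta_1)\le\eta(1-m)\le4\eta(1-\lambda).
\]
Since $\gamma\ge15/31$, Lemma \ref{unc}(ii) gives
\[
\frac{2G}{K^2}\ge(1-\lambda)\Big(\alpha^2-\frac{28\eta}{\gamma^2}\Big)\ge\frac12(1-\lambda)\alpha^2 .
\]
Finally, $\lambda\le\Y^{1/4}$ by \eqref{trap}.

(ii) Now $\X\le1/50$. If $m>0$, Lemma \ref{key} gives $\tau\ge\eta_1/e$. Apply Lemma \ref{alg} with $\tau_0=\eta_1/e$ and $\lambda=e\X<0.055$. Its negative terms add up to at most $(\beta+2+\theta^2)\eta\X/\gamma^2$. By Lemma \ref{unc}(i) and $\beta\gamma=\theta\ge5/7$,
\[
\frac{2G}{\alpha^2K^2}\ge0.945(\beta+0.945)-\frac29\Big(1+\frac{49}{25}(\beta+2)\Big)\ge0.3 .\qedhere
\]
\end{proof}

\section{Scattering in the energy space}

Let $u_0$ satisfy the hypotheses of Theorem \ref{main} or of Theorem \ref{second}. Consider
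\[
\K=\{v\in H:\ M(v)\le M(u_0),\ E(v)\le E(u_0),\ \X(v)\le1\}.
\]
By \eqref{trap}, $\K$ is bounded in $H$, say by $\rho$, and $\X\le\Y\le\Y(u_0)<1$ on $\K$. By continuity, $\K$ is invariant under the flow. Hence solutions in $\K$ are global, as in \cite{FLP}.

Let $S=M+E$. Suppose $v_n\in\K$ and $v_n\rightharpoonup v$, and put $r_n=v_n-v$. Each of $M$, $K$ and $E$ splits into its values at $v$ and at $r_n$, up to $o(1)$; for $E$ this is the Brezis-Lieb lemma. So $\X(v)\le1$, and $\X(r_n)\le1$ for large $n$. By \eqref{trap} we conclude that $v\in\K$ and
\begin{equation}\label{split}
S(v_n)\ge S(v)+c\|v_n-v\|_H^2+o(1).
\end{equation}

The map $u(t,x)\mapsto u(-t,-x)$ preserves the equation and $\K$, so it suffices to prove forward scattering. Suppose that it fails. Let $S_*$ be the infimum of $S$ over the solutions in $\K$ that do not scatter forward.

Take $\varepsilon=\varepsilon(\rho)$ from Proposition \ref{small}. Call $l\in\Z$ \emph{bad} for $u$ if $d(u(t))>\varepsilon$ for some $t\in[l,l+1]$. To each bad $l$ we attach a point $(t,x)$ with $t\in[l,l+1]$ and $\|u(t)\|_{L^2(x,x+1)}>\varepsilon$. A solution in $\K$ fails to scatter forward exactly when it has arbitrarily large bad integers.

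\begin{lemma}\label{cc}
Let $u_n$ be solutions in $\K$ that do not scatter forward, with $S(u_n)\to S_*$. Let $l_n^1<l_n^2<\cdots$ be consecutive bad integers of $u_n$, with attached points $(t_n^i,x_n^i)$. Then, along a subsequence:
\begin{itemize}
\item[(a)] $u_n(t_n^1,\cdot+x_n^1)$ converges in $H$ to the datum of a solution that does not scatter forward;
\item[(b)] $|t_n^2-t_n^1|+|x_n^2-x_n^1|$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
By a diagonal argument, we may assume that $M(u_n)$ converges and that $u_n^i=u_n(\cdot+t_n^i,\cdot+x_n^i)$ converges to a solution $v^i$ in $\K$, in the sense of Corollary \ref{weak}. By Rellich's theorem, $\|v^i(0)\|_{L^2(0,1)}\ge\varepsilon$. We may also assume that all the differences $t_n^i-t_n^{i'}$ and $x_n^i-x_n^{i'}$ have limits in $[-\infty,\infty]$. Write $i\sim i'$ if both limits are finite.

Fix $i$ and let $T_n=t_n^i-t_n^1$. We claim that
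\begin{equation}\label{prof}
U(T_n)u_n^i(-T_n)\rightharpoonup\psi^i\quad\text{for some $\psi^i$ with }M(\psi^i)=M(v^i).
\end{equation}
If $T_n$ is bounded, this follows from Corollary \ref{weak}. Suppose $T_n\to\infty$. The interval $[t_n^1,t_n^i]$ is covered by $i$ unit intervals and fewer than $i$ intervals on which $d(u_n)\le\varepsilon$. The Sobolev embedding and Proposition \ref{small} then give
\[
\|f(u_n^i)\|_{L^{5/3}([-T_n,0];L^1)}\le C_i .
\]
Also $d(v^i(t))\le\varepsilon$ for all sufficiently negative $t$. Otherwise, for large $n$, $u_n$ would have more than $i$ bad integers in $[l_n^1,l_n^i]$. So $v^i$ scatters backward, and $U(T)v^i(-T)$ has a limit $\psi^i$ in $H$ as $T\to\infty$. Clearly $M(\psi^i)=M(v^i)$.

If $\widehat\phi\in C_c^\infty(\R\setminus\{0\})$, then $\|U(s)\phi'\|_\infty\le C|s|^{-1/2}$. By Duhamel's formula and H\"older's inequality,
\[
\big|\ip{U(T)u_n^i(-T)-U(T_n)u_n^i(-T_n)}\phi\big|
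=\Big|\int_{-T_n}^{-T}\ip{f(u_n^i(s))}{U(s)\phi'}\,ds\Big|\le CT^{-1/10}.
\]
Letting $n\to\infty$ and then $T\to\infty$ proves \eqref{prof}.

Set $g_n^i=U(t_n^1-t_n^i)\psi^i(\cdot-x_n^i)$. By \eqref{prof}, $\ip{u_n(t_n^1)}{g_n^i}\to M(v^i)=\|g_n^i\|_2^2$. If $i\not\sim i'$, then $\ip{g_n^i}{g_n^{i'}}\to0$. Summing over one representative of each class, Bessel's inequality gives
\begin{equation}\label{bessel}
\sum M(v^i)\le\lim M(u_n).
\end{equation}
Each term is at least $\varepsilon^2$. So there are finitely many classes, and one of them is infinite.

Let $i$ belong to an infinite class. Then $d(v^i(t))\ge\varepsilon$ at the times $\lim_n(t_n^{i'}-t_n^i)$, $i'\sim i$, and these times are unbounded above. Hence $v^i$ does not scatter forward, and $S(v^i)\ge S_*$. By \eqref{split}, $u_n^i(0)\to v^i(0)$ in $H$. Thus $M(v^i)=\lim M(u_n)$, and \eqref{bessel} shows that there is only one class. In particular $1\sim2$, and we may take $i=1$.
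\end{proof}

\begin{corollary}\label{crit}
There are a solution $v\neq0$ in $\K$ and a Lipschitz function $y$ such that $\{v(t,\cdot+y(t)):t\ge0\}$ has compact closure $\mathcal O\subset\K$.
\end{corollary}

\begin{proof}
Applied to a minimizing sequence, Lemma \ref{cc} gives a solution $v$ that does not scatter forward and has $S(v)=S_*$. Let $l^1<l^2<\cdots$ be its positive bad integers, with points $(t^i,x^i)$. Apply the lemma to the constant sequence $v$, starting from arbitrary bad integers. It shows that $\{v(t^i,\cdot+x^i)\}$ is precompact and that $|t^{i+1}-t^i|+|x^{i+1}-x^i|$ is bounded. Let $y$ be piecewise linear with $y(l^i)=x^i$. The continuity of the flow and a time translation finish the proof.
\end{proof}

To rule out this solution we localize Tao's identity. Fix a real even Schwartz function $\chi$ with $\chi(0)=1$ and $\operatorname{supp}\widehat\chi\subset[-1,1]$. For $R\ge1$ let $\chi_R=\chi(\cdot/R)$ and $\varphi(x)=\int_0^x\chi_R^2$. Define
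\[
\mathcal M(u)=\int\varphi u^2,\qquad\mathcal E(u)=\frac12\ip{\varphi u}{Au}-\frac1q\int\varphi u^q .
\]
Both are $O(R)$ on bounded subsets of $H$.

\begin{lemma}\label{loc}
Let $u$ be a smooth solution with $\|u\|_H\le2\rho$, and let $z=\chi_Ru$ and $f=f(u)$. Up to errors $O(1/R)$,
\begin{align*}
\ip{\varphi'u}{Au}&=K(z),\\
-\frac d{dt}\mathcal M(u)&=(\beta+1)K(z)-\frac{2p}q\int\chi_R^2u^q,\\
-\frac d{dt}\mathcal E(u)&=\frac{\beta+1}2\|Az\|_2^2-\frac{\beta+2}2\ip{Az}{\chi_Rf}+\frac12\|\chi_Rf\|_2^2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $w=Au-f$, so that $u_t=w_x$, and let $B=\partial_x[A,\varphi]$. Integration by parts gives
\[
-\frac d{dt}\mathcal M=\ip{[A\partial_x,\varphi]u}u-\frac{2p}q\int\varphi'u^q,\qquad
-\frac d{dt}\mathcal E=\frac12\int\varphi'w^2+\frac12\ip{Bu}w .
\]
Write $a(\xi)=|\xi|^\beta$. The forms $\ip{\varphi'u}{Au}$, $\ip{[A\partial_x,\varphi]u}u$, $\int\varphi'(Au)^2$ and $\ip{Bu}{Au}$ have Fourier kernels $b(\xi,\xi')\widehat{\varphi'}(\xi-\xi')$. After symmetrization, $b$ is, respectively,
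\[
\frac{a(\xi)+a(\xi')}2,\qquad\frac{\xi a(\xi)-\xi'a(\xi')}{\xi-\xi'},\qquad a(\xi)a(\xi'),\qquad
\frac{\xi a(\xi)+\xi'a(\xi')}2\,\frac{a(\xi)-a(\xi')}{\xi-\xi'} .
\]
Each $b$ is symmetric, locally bounded, and smooth near the diagonal away from the origin. It is homogeneous of degree $r\in\{\beta,2\beta\}$. On the diagonal $b=b_0|\xi|^r$, with $b_0=1$, $\beta+1$, $1$ and $\beta$, respectively.

The difference between such a form and $b_0\|D^{r/2}z\|_2^2$ has, up to a constant, the kernel
\[
\int\big(b(\xi,\xi')-b_0|\zeta|^r\big)\,\widehat{\chi_R}(\xi-\zeta)\,\widehat{\chi_R}(\zeta-\xi')\,d\zeta .
\]
The product of the last two factors is symmetric in $\zeta$ about $\mu=(\xi+\xi')/2$. So we may replace $|\zeta|^r$ by $\frac12(|\zeta|^r+|2\mu-\zeta|^r)$. On the support, Taylor's formula and homogeneity then bound the parenthesis by
\[
CR^{-2}(|\mu|+R^{-1})^{r-2}\le CR^{-1}(1+|\mu|)^\beta .
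\]
Here we used $1\le r\le\beta+2$. By Young's inequality, the difference is $O(R^{-1}\|u\|_H^2)$.

The operator $B$ has Fourier kernel $\xi\,\frac{a(\xi)-a(\xi')}{\xi-\xi'}\,\widehat{\varphi'}(\xi-\xi')$. The same comparison, to first order only, gives
\[
\|[A,\chi_R]u\|_2+\|Bu-\beta\chi_RAz\|_2\le CR^{-1}\|u\|_{H^{\beta-1}}\le C/R .
\]
This handles the terms that are linear in $f$, because $\|f\|_2\le C$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{second}]
Let $v$, $y$ and $\mathcal O$ be as in Corollary \ref{crit}, and put $M_0=M(v)$ and $E_0=E(v)$. Given $T>0$ and a small $\delta>0$, Theorem \ref{lwp} provides a smooth solution $u$ with $\|u(t)-v(t)\|_H\le\delta$ on $[0,T]$. Set
\[
\tilde u(t)=u(t,\cdot+y(t)),\qquad z=\chi_R\tilde u,\qquad\Phi(t)=M_0\,\mathcal E(\tilde u)-E_0\,\mathcal M(\tilde u).
\]
Then $|\Phi|\le CR$. Below, $o(1)$ tends to zero as $R\to\infty$ and $\delta\to0$, uniformly in $t$ and $T$.

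Since $\mathcal O$ is compact,
\[
\|z-\tilde u\|_H+\operatorname{dist}_H(z,\mathcal O)=o(1).
\]
It follows that $M(z)=M_0+o(1)$, $E(z)=E_0+o(1)$ and $\|\chi_Rf(\tilde u)-f(z)\|_2=o(1)$. As $y'$ is bounded, Lemma \ref{loc} gives, for almost every $t$,
\begin{align*}
-\Phi'&=M_0J_E(z)-E_0J_M(z)+y'\big(M_0E(z)-E_0M(z)\big)+o(1)(1+\|Az\|_2)\\
&=G(z)+o(1)\big(1+\|Az\|_2^2\big).
\end{align*}

We have $\X(z)\le\Y(u_0)+o(1)$ and $\Y(z)\le\Y(u_0)+o(1)$. So Proposition \ref{coer} applies to $z$ and gives $G(z)\ge c\,\alpha^2K(z)^2$. Since $0\notin\mathcal O$, the quantities $M(z)$, $K(z)$ and $\|z\|_q$ are bounded above and below. By Lemma \ref{unc}(i), $\alpha$ is then bounded below. Consequently
\[
G(z)\ge c\big(1+\|Az\|_2^2\big),
\]
with $c>0$ independent of $R$, $\delta$ and $T$.

Fix $R$ large and $\delta$ small. Then $-\Phi'\ge c/2$ almost everywhere on $[0,T]$, so $cT/2\le CR$. This is false for large $T$. Hence every solution in $\K$ scatters, and both theorems follow.
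\end{proof}

\end{document}
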